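\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vir}{\mathrm{Vir}}
\newcommand{\wt}{\mathrm{wt}\,}
\DeclareMathOperator{\Res}{Res}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Unitary VOAs of maximal growth]{Classification of unitary vertex operator algebras of central charge 24 with maximal growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a simple unitary vertex operator algebra of central charge $24$, with no assumption on its modules. We prove that $\limsup_{y\to+0}e^{-2\pi/y}\chi_V(iy)\le1$, with equality exactly when $V$ is strongly rational and holomorphic. Hence $71$ algebras attain the bound, and each is determined by its weight one Lie algebra. If $V_1=0$, we prove that $\dim V_2\le196884$, with equality only for the moonshine module. We also show, without unitarity, that the moonshine module is the only simple vertex operator algebra of central charge $24$ with character $j-744$.
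\end{abstract}
\maketitle

\section{Introduction}

Holomorphic vertex operator algebras (VOAs) of central charge $24$ are the counterparts of the Niemeier lattices. Schellekens \cite{Sc} listed $71$ candidates for their weight one Lie algebras. Lam and Shimakura \cite{LS} proved that this Lie algebra is a complete invariant in the framed case, where $56$ of the candidates occur. The framing hypothesis has since been removed. The case $V_1\neq0$ is the work of many authors (see \cite{EMS,MS,BLS} and the references there). The case $V_1=0$, in which only the moonshine module $V^\natural$ occurs, is a recent computer-assisted theorem of Dong, Jiang, Jing and Ren \cite[Theorem 1.1]{DJJR}. Together these results give:

\begin{theorem}\label{Known}
Up to isomorphism there are exactly $71$ strongly rational holomorphic VOAs of central charge $24$. Their weight one Lie algebras are pairwise non-isomorphic.
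\end{theorem}

All $71$ are unitary \cite{DL,La,CGGH}. The hypotheses of Theorem \ref{Known} have been weakened in two ways. Corollary 15.5 of \cite{DJJR} treats $C_2$-cofinite VOAs with $V_1=0$ and only one irreducible module, and for simple unitary VOAs rationality is equivalent to $C_2$-cofiniteness \cite{RC}. In both cases one has to know beforehand that $V$ has no other irreducible module.

In this article we show that, for unitary VOAs, all these hypotheses can be replaced by one inequality on the growth of $\dim V_n$. Put $J=j-744$ and
\[
\chi_V(\tau)=\sum_{n}(\dim V_n)q^{n-1}\quad(q=e^{2\pi i\tau}),\qquad Q(V)=\limsup_{y\to+0}e^{-2\pi/y}\chi_V(iy).
\]
Our main result is the following.

\begin{theorem}\label{MainT}
Let $V$ be a simple unitary VOA of central charge $24$. Then $\chi_V$ converges on the upper half plane and $Q(V)\le1$. Moreover, the following are equivalent:
\begin{enumerate}[{\rm (1)}]
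\item $Q(V)=1$;
\item $\chi_V(-1/\tau)=\chi_V(\tau)$;
\item $V$ is strongly rational and holomorphic.
\end{enumerate}
Consequently exactly $71$ simple unitary VOAs of central charge $24$ satisfy $Q(V)\ge1$, and each of them is determined by the Lie algebra $V_1$.
\end{theorem}

\begin{remark}
Condition (1) holds as soon as $\dim V_n\ge(1-o(1))\dim V^\natural_n$. For an even lattice $K$ of rank $24$ we have $Q(V_K)=(\det K)^{-1/2}$. If $V$ is already known to be strongly rational and its other irreducible modules have positive weights, then $Q(V)$ is the entry $S_{00}$ of the $S$-matrix, and the equivalence follows from \cite{DJX}. In Theorem \ref{MainT}, $V$ is not even assumed to be finitely generated.
\end{remark}

Let us explain the method. The module of $V\otimes V$ twisted by the transposition has lowest weight $3/2$. As in the work of Dixon, Ginsparg and Harvey \cite{DGH}, we regard the corresponding twist field $G$ as a supercurrent. For every $V$ its modes satisfy explicit anticommutation relations on $V\otimes V$, but in general these fail on the twisted module. (For conformal nets, the same twisted sector was used by Longo and Xu \cite{LoX} to study complete rationality.) We show that if $Q(V)=1$, then certain sums of squares on $V\otimes V$ give inequalities on the twisted module. The argument then splits into two cases.

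\medskip
\noindent\textbf{Case (i): $V_1\neq0$.} One such inequality forces the conformal vector to be the Sugawara vector of $V_1$. Thus $V$ extends an affine or a Heisenberg VOA, and known results apply.

\medskip
\noindent\textbf{Case (ii): $V_1=0$.} Another inequality gives $\dim V_2\ge196884$. We then use the following analogue of the solution of the kissing number problem in dimension $24$ \cite[Chapters 13, 14]{CS}. An analogue of the sphere packing problem, for strongly rational VOAs, was studied by H\"ohn \cite{Ho}.

\begin{theorem}\label{TKiss}
Let $V$ be a simple unitary VOA of central charge $24$ with $V_1=0$. Then $\dim V_2\le196884$. Equality holds if and only if $V$ is strongly rational and holomorphic, that is, $V\cong V^\natural$.
\end{theorem}

If the whole character is given, unitarity is unnecessary in this case.

\begin{theorem}\label{TJ}
A simple VOA of central charge $24$ with character $J$ is strongly rational and holomorphic, and hence is isomorphic to $V^\natural$.
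\end{theorem}

This is the uniqueness conjecture of \cite{FLM} in the form stated by Miyamoto \cite{Mi23}, who proved that such a VOA is $C_2$-cofinite.

\begin{remark}
(1) We do not reprove Theorem \ref{Known}. It is used, and with it the preprint \cite{DJJR}, only to identify a VOA once we have shown it to be strongly rational and holomorphic.

(2) Both upper bounds require unitarity, as $V^\natural\otimes V^\natural\otimes L(-24,0)$ shows. The equality statement of Theorem \ref{TKiss} requires $V_1=0$, since the non-holomorphic VOA $V_{D_{24}}$ has $\dim V_2=196884$.

(3) For $V_1\ne0$ we leave two questions open: whether $\dim V_2\le196884$ for unitary $V$, and whether (2) implies (3) in Theorem \ref{MainT} for all self-dual VOAs of CFT type.
\end{remark}

The article is arranged as follows. Section \ref{pre} collects facts on the twisted module, and Section \ref{sec:3} establishes the anticommutation relations. Theorems \ref{TKiss} and \ref{TJ} are proved in Section \ref{sec:4}, and Theorem \ref{MainT} in Section \ref{sec:5}. Appendix A derives a differential equation needed in Section \ref{sec:4}.

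\section{Preliminaries}\label{pre}
\begin{center}
{\bf Notations}

\begin{small}
\begin{tabular}{ll}
\\
$\omega$, $\ell_n$& the conformal vector of $V$ and its modes.\\
$\vir$& the subVOA of $V$ generated by $\omega$.\\
$P_k$& the space of primary vectors in $V_k$.\\
$N$& the dimension of $V_1$.\\
$U$, $U^\pm$& the VOA $V\otimes V$ and the eigenspaces of the transposition.\\
$\nu$, $L_n$& the conformal vector of $U$ and its modes.\\
$T$, $\sigma$& the twisted $U$-module and its lowest weight vector.\\
$A^*$& the adjoint of an operator $A$.\\
$M(1)$, $M(1,p)$& the rank one Heisenberg VOA and its Fock modules.\\
$\theta_2$, $\theta_3$& the series $\sum_{n\in\Z+1/2}q^{n^2/2}$ and $\sum_{n\in\Z}q^{n^2/2}$.
\end{tabular}
\end{small}
\end{center}

\subsection{Vertex operator algebras}
We follow \cite{FLM,FHL}. A VOA is \emph{strongly rational} if it is simple, self-dual, rational, $C_2$-cofinite and of CFT type. It is then \emph{holomorphic} if it has only one irreducible module. For $a$ of weight $k$ we write
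\[
Y(a,x)=\sum_na_nx^{-n-k}=\sum_na_{(n)}x^{-n-1}.
\]

From now on, $V$ is a VOA of CFT type and central charge $24$ with a non-degenerate invariant bilinear form such that $(\1,\1)=1$. This covers the VOAs in Theorems \ref{MainT}, \ref{TKiss} and \ref{TJ} (see \cite{Li,DL}). The form is symmetric, and
\begin{equation}\label{adj}
a_n^*=(-1)^k\sum_{i\ge0}\frac1{i!}(\ell_1^ia)_{-n}\qquad(a\in V_k).
\end{equation}
By the Kac determinant formula, $V$ is an orthogonal sum $\bigoplus_iM^i$ of irreducible Virasoro modules, each generated by a primary vector of norm one.

The VOA $V$ is \emph{unitary} if it has a real form on which the bilinear form is positive definite \cite{DL}. In that case the spaces and operators constructed below are defined over $\R$. In all inequalities we use their real forms, and write $\|v\|^2=(v,v)$.

\subsection{The twisted module}
Barron, Dong and Mason \cite{BDM} constructed a $U$-module $T$ twisted by the transposition. Its underlying space is $V$, and
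\[
Y_T(a\otimes\1,x^2)=Y(\Delta(x)a,x),\qquad Y_T(\1\otimes a,x^2)=Y(\Delta(-x)a,-x),
\]
where $\Delta(x)=\exp(\sum_{j\ge1}c_jx^{-j}\ell_j)(2x)^{-\ell_0}$ for certain rational numbers $c_j$. On $T$ we have $L_n=\frac12\ell_{2n}+\frac32\delta_{n,0}$, so $V_k$ is the subspace of weight $(k+3)/2$.

We write $\sigma$ for $\1$ viewed in $T$, and $T^+$, $T^-$ for the sums of the $V_k$ with $k$ even and odd, respectively. The modes of $U^+$ are indexed by $\Z$, and applied to $\sigma$ they span $T^+$. The modes of $U^-$ are indexed by $\Z+\frac12$ and send $\sigma$ into $T^-$.

The form of $V$ is invariant for $Y_T$. Indeed, this is clear from the formulas above when $a$ is primary or $a=\omega$, and these fields generate the action of $U$. By associativity,
\begin{equation}\label{ab}
Y_T(a\otimes b,x^2)\sigma=e^{-x\ell_{-1}}Y(\Delta(x)a,2x)\Delta(-x)b.
\end{equation}
Using invariance and skew symmetry, we deduce that
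\begin{equation}\label{orth}
(Y_T(u,1)\sigma,\vir)=0\qquad\text{for }u\in M^i\otimes M^j,\ i\ne j.
\end{equation}

\begin{notation}
Put $\varepsilon(u)=(Y_T(u,1)\sigma,\sigma)$ for $u\in U$. Let $\varepsilon_n\in U_n^+$ be the vector which represents $\varepsilon$ on $U_n$, and put $t=16\varepsilon_2$. Let $h^1,\dots,h^N$ be an orthonormal basis of $V_1$, and put $S=-\sum_ah^a_{-1}h^a$.
\end{notation}

\begin{lemma}\label{Lt}
We have $\varepsilon_0=\1$, $\varepsilon_1=0$ and $t=\nu+\sum_ah^a\otimes h^a$. Moreover,
\[
t_0\sigma=\tfrac32\left(1+\tfrac N{24}\right)\sigma,\qquad t_{-1}\sigma=\tfrac12\omega+\tfrac14S.
\]
\end{lemma}
\begin{proof}
By \eqref{orth}, $\varepsilon$ kills $a\otimes\1$ and $\1\otimes a$ for $a\perp\vir$. Also $\varepsilon(\nu)=3/2=(\nu,\nu)/16$. For $h,h'\in V_1$ we have $h_1h'=-(h,h')\1$. So \eqref{ab} gives $\varepsilon(h\otimes h')=(h,h')/16$ and $(h\otimes h)_{-1}\sigma=-h_{-1}h/4$. The lemma follows.
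\end{proof}

\subsection{The character and the functional $\varepsilon$}
The next lemma is the familiar relation between four twist fields and the torus. We reduce it to the case of a free boson, computed in \cite{DFMS,Za}, which reads as follows. Put $\lambda=\theta_2^4/\theta_3^4=16q^{1/2}+\cdots$, and define $\varepsilon$ in the same way for $M(1)$ or a rank one lattice VOA. The transposition fixes the sum of the two bosons and negates their difference, so that $\sigma$ is the $\Z_2$-twist field of the difference. The summand $M(1,p)\otimes M(1,-p)$ then contributes
\begin{equation}\label{Zam}
q^{p^2/2}(1-\lambda)^{-1/8}\theta_3^{-1}
\end{equation}
to $\sum_n(\varepsilon_n,\varepsilon_n)\lambda^n$.

\begin{lemma}\label{Lchar}
As formal series in $q^{1/2}$,
\[
\sum_{n\ge0}(\varepsilon_n,\varepsilon_n)\lambda^n=\frac{\lambda^2}{256(1-\lambda)}\chi_V.
\]
In particular, if $V_1=0$, then $32(\varepsilon_4,\varepsilon_4)=99+(\dim V_2-196884)/2048$.
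\end{lemma}
\begin{proof}
By \eqref{ab}, the restriction of $\varepsilon$ to $M^i\otimes M^i$ depends only on the lowest weight of $M^i$. By \eqref{orth}, the difference of the two sides is therefore $\sum_k(\dim P_k)R_k$, with series $R_k\in\lambda^{2k}\C[[\lambda]]$ independent of $V$.

The functional $\varepsilon$ is multiplicative for tensor products. So \eqref{Zam} and the identity $256\eta^{24}=\theta_3^{24}\lambda^2(1-\lambda)^2$ prove the formula for $M(1)^{\otimes24}$, and for $M(1)^{\otimes23}\otimes V_{\Z\alpha}$ with $(\alpha,\alpha)=2k$. Subtracting these two cases expresses $R_k$, for each $k\ge1$, in terms of the $R_{k'}$ with $k'>k$. Hence $R_k=0$ for $k\ge1$, and then $R_0=0$.

Finally, $j=256(1-\lambda+\lambda^2)^3/\lambda^2(1-\lambda)^2$. Thus for $\chi_V=J$ the coefficient of $\lambda^4$ on the right is $99/32$. Adding $q$ to $\chi_V$ increases it by $2^{-16}$.
\end{proof}

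\section{Anticommutation relations for the twist field}\label{sec:3}
In this section we define the twist field and compute its anticommutators on $U$. Unitarity is not assumed.

\begin{definition}
For $v\in T$ and $u\in U$ put $\mathcal{Y}(v,z)u=e^{zL_{-1}}Y_T(u,-z)v$, where $(-z)^p$ means $(-1)^{\lfloor p\rfloor}z^p$. Set
\[
G(z)=\sqrt{32}\,\mathcal{Y}(\sigma,z)=\sum_rG_rz^{-r-3/2}.
\]
Thus $G_r:U^\pm\to T^\pm$ lowers weights by $r$, with $r\in\Z+\frac12$ on $U^+$ and $r\in\Z$ on $U^-$. We define $G_r:T^\pm\to U^\pm$ as the adjoint of $G_{-r}$.
\end{definition}

By \cite[Section 5.4]{FHL}, $\mathcal{Y}$ is an intertwining operator of $U^+$-modules. Hence for $a\in U_k^+$ we have, on $U$,
\begin{equation}\label{comm}
[a_n,G(z)]=\sqrt{32}\sum_{j=0}^{k-1}\binom{n+k-1}{j}z^{n+k-1-j}\,\mathcal{Y}(a_{(j)}\sigma,z).
\end{equation}
In particular $[L_n,G_r]=(n/2-r)G_{n+r}$ on $U$, and by adjointness on $T$. If $u\in U^\pm$ and $v\in T^\pm$ are homogeneous, $L_1v=0$ and $r=\wt u-\wt v$, then
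\begin{equation}\label{pair}
(G_ru,v)=\pm\sqrt{32}\,(Y_T(u,1)\sigma,v),
\end{equation}
where the sign depends only on $r$. We also have
\begin{equation}\label{Gsigma}
G_{-3/2}\1=\sqrt{32}\,\sigma,\qquad G_{3/2-n}\sigma=(-1)^n\sqrt{32}\,\varepsilon_n.
\end{equation}

On both $U^\pm$ and $T^\pm$, put
\[
D_{r,s}=G_rG_s+G_sG_r-2t_{r+s}-(16r^2-4)\delta_{r+s,0}.
\]
A direct calculation gives
\begin{equation}\label{LD}
[L_n,D_{r,s}]=(n/2-r)D_{r+n,s}+(n/2-s)D_{r,s+n}
\end{equation}
for $n=\pm1$, and for all $n$ if $V_1=0$, in which case $t=\nu$.

\begin{proposition}\label{Panti}
The operators $D_{r,s}$ vanish on $U^+$ and on $U^-$.
\end{proposition}
\begin{proof}
By \eqref{LD} and induction on weights, it is enough to prove $(D_{r,s}u,u')=0$ for quasi-primary vectors $u,u'\in U^\pm$ of weights $m,n$ with $r+s=m-n$. For such $r,s$ put $\rho=(r-s)/2$ and $A(\rho)=(G_su,G_{-r}u')$. We must compute $A(\rho)+A(-\rho)$. In this proof $\lambda$ is an independent variable. Set
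\[
F(\lambda)=\sum_\rho A(\rho)\lambda^\rho,\qquad H(\lambda)=\sum_{j\ge0}(u_{-j}\sigma,u'_{-j}\sigma)\lambda^j.
\]

Put $\lambda=zw$, $z'=z/(1-\lambda)$ and $w'=w/(1-\lambda)$. The $\mathfrak{sl}_2$-relations and $[L_1,u_{-j}]=(m+j-1)u_{1-j}$ give
\begin{gather*}
e^{zL_1}e^{wL_{-1}}=e^{w'L_{-1}}(1-\lambda)^{-2L_0}e^{z'L_1},\\
(1-\lambda)^{-L_0}e^{z'L_1}Y_T(u,-w)\sigma=(1-\lambda)^{m-3/2}Y_T(u,-w)\sigma,
\end{gather*}
and likewise for $u'$. Applying these to $(G(w)u,G(z)u')$, we obtain
\begin{equation}\label{FH}
F(\lambda)=32(-1)^{m+n}(\lambda^{-1/2}-\lambda^{1/2})^{m+n-3}H(\lambda).
\end{equation}
By invariance, $H(\lambda)=(-1)^n\lambda^m(Y_T(u',1)Y_T(u,\lambda)\sigma,\sigma)$. By locality, a power of $1-\lambda$ times $H$ is a Laurent polynomial in $\lambda^{1/2}$. Exchanging the two fields gives $H(1/\lambda)=(-1)^{m+n}H(\lambda)$. Hence $\lambda^{-\rho}F(\lambda)$ is a rational function with poles only at $0,1,\infty$, and $F(1/\lambda)=-F(\lambda)$. So the residues of $\lambda^{-\rho-1}F(\lambda)d\lambda$ at $0$ and $\infty$ are $A(\rho)$ and $A(-\rho)$. By the residue theorem,
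\[
A(\rho)+A(-\rho)=\Res_{\zeta=0}e^{\rho\zeta}F(e^{-\zeta}).
\]

Near $\lambda=1$, associativity and \eqref{FH} give
\[
F(\lambda)=\frac{32\lambda^{(m-n+3)/2}}{(1-\lambda)^3}\sum_{k\ge0}\Bigl(\frac{1-\lambda}{\lambda}\Bigr)^k(-1)^m\varepsilon(u'_{m-k}u).
\]
For $k=0,1,2$ the number $(-1)^m\varepsilon(u'_{m-k}u)$ equals $(u,u')$, $0$ and $(t_{m-n}u,u')/16$, respectively. For the last value, note that $u\perp L_{-1}U$, so that skew symmetry gives
\[
(u'_{m-2}u,t)=(-1)^n(u,u'_{2-m}t)=(-1)^m(u,t_{n-m}u').
\]
Since $(u,u')=0$ unless $m=n$, we get
\[
F(e^{-\zeta})=(32\zeta^{-3}-4\zeta^{-1})(u,u')+2\zeta^{-1}(t_{m-n}u,u')+O(1).
\]
Thus $A(\rho)+A(-\rho)=(16\rho^2-4)(u,u')+2(t_{r+s}u,u')$. As $\rho=r$ when $m=n$, this is the assertion.
\end{proof}

\section{VOAs with trivial weight one subspace}\label{sec:4}
In this section we prove Theorems \ref{TKiss} and \ref{TJ}. We assume throughout that $V_1=0$, so that $t=\nu$.

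\subsection{Casimir vectors}
Let $\{u^i\}$ be the orthonormal basis of $P_2$ formed by generators of the modules $M^i$. Following Matsuo \cite{Ma}, we consider the Casimir vectors $\kappa_m=\sum_iu^i_{2-m}u^i\in V_m$. Both theorems will be deduced from the condition
\begin{equation}\label{Cond}
\dim V_2=196884\quad\text{and}\quad(\kappa_m,P_m)=0\ \text{ for }m=2,4,6.
\end{equation}

\begin{notation}
Put $e_i=u^i\otimes u^i$ and $e_i'=\ell_{-1}u^i\otimes u^i-u^i\otimes\ell_{-1}u^i$. Let $e=\sum_ie_i$ and $e'=\sum_ie_i'$.
\end{notation}

For a quasi-primary vector $\varphi\in V_m$, \eqref{ab} and the derivative property give
\begin{equation}\label{ee}
(Y_T(e_i,1)\sigma,\varphi)=2^{m-8}(u^i_{2-m}u^i,\varphi),\qquad Y_T(e_i',1)\sigma=\tfrac12\ell_{-1}Y_T(e_i,1)\sigma.
\end{equation}
Moreover $G_r(\vir\otimes\vir)\subset\vir$, and $G_r\vir\subset\bigoplus_iM^i\otimes M^i$ by \eqref{orth}. In weights at most $3$ this sum reduces to $\vir\otimes\vir$. Therefore
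\begin{equation}\label{low}
G_sG_rv\in\vir\qquad\text{if }v\in\vir\text{ and }G_rv\text{ has weight at most }3.
\end{equation}

\begin{lemma}\label{LJ}
Assume that $\chi_V=J$. Then $G_0:U_n^-\to V_{2n-3}$ is bijective for $n\ge3$, and $V$ satisfies \eqref{Cond}.
\end{lemma}
\begin{proof}
By Proposition \ref{Panti}, $G_0^2=n-2$ on $U_n^-$, so the map is injective. The Hecke relation
\[
J(\tau)^2-J(2\tau)=J(\tau/2)+J((\tau+1)/2)+2\cdot196884
\]
gives $\dim U_n^-=\dim V_{2n-3}$ for $n\ge3$, so it is bijective. Hence $T^-=G_0U^-$, and $D_{0,0}=0$ on $T^-$. Applying \eqref{LD} twice, we get $D_{r,s}=0$ on $T^-$ for all $r,s\in\Z$.

The vector $v=\ell_{-1}\omega\in T^-$ has weight $3$, and $L_1v=0$. By \eqref{pair} and \eqref{ee}, the number $(G_{-2}v,e_i')=\pm\sqrt{32}/16$ is independent of $i$. Hence $G_{-2}v\in\alpha e'+\vir\otimes\vir$ with $\alpha\ne0$.

Let $m\in\{2,4,6\}$ and $r=3-m/2$. From $D_{r,-2}v=0$ and \eqref{low} we get $G_re'\in\vir\cap V_{m+1}$. For $\varphi\in P_m$, the vector $\ell_{-1}\varphi$ is orthogonal to $\vir$ and is killed by $L_1$. So \eqref{pair} and \eqref{ee} give
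\[
0=(G_re',\ell_{-1}\varphi)=\pm\sqrt{32}\,m\,2^{m-8}(\kappa_m,\varphi).\qedhere
\]
\end{proof}

The next lemma uses a differential equation of the kind introduced by Tuite \cite{Tu}. It is proved in Appendix A.

\begin{lemma}\label{LODE}
Assume \eqref{Cond}. If $M$ is an irreducible ordinary $V$-module with rational lowest weight, then $\chi_M$ is a multiple of $J$. In particular $\chi_V=J$.
\end{lemma}

\begin{proposition}\label{Phol}
If $V$ satisfies \eqref{Cond}, then it is strongly rational and holomorphic.
\end{proposition}
\begin{proof}
Since $\chi_V=J$, $C_2$-cofiniteness is Miyamoto's theorem \cite{Mi23}. We give a short version of his argument, with $G_0$ in place of the bracket of the monster Lie algebra.

Let $n\ge5$. By Lemma \ref{LJ} and \eqref{ab}, $V_{2n-3}$ is spanned modulo $\ell_{-2}V$ by vectors $\ell_{-1}^ia_{(-j-1)}b$ with $i\ge0$ and $\wt a+\wt b\le n$. Comparing weights gives $i+j\ge n-3\ge2$. Such vectors lie in $C_2(V)$, and so do their images under $\ell_1$. Now $\ell_1V_{2n-3}=V_{2n-4}$ and $\ell_1\ell_{-2}V\subset\ell_{-2}V+\ell_{-1}V$. Hence
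\[
V_m\subset C_2(V)+\ell_{-2}V_{m-2}\qquad(m\ge6).
\]
As $\kappa_6=\sum_iu^i_{(-3)}u^i$ lies in $C_2(V)$, formula \eqref{kappa6} shows that $\omega^3=0$ in the algebra $V/C_2(V)$. Thus $V_m\subset C_2(V)$ for $m\ge10$.

For a $C_2$-cofinite VOA, the irreducible admissible modules are ordinary and have rational weights \cite{ABD,Mi04}, and finitely generated admissible modules have finite length \cite{Hu09}. Let $M$ be a finitely generated admissible module. By Lemma \ref{LODE}, each composition factor of $M$ has lowest weight $0$ and has no vector of weight $1$. So $M$ is generated by the generalized $0$-eigenspace of $\ell_0$, and $\ell_{-1}$ kills this space. A non-zero vector killed by $\ell_{-1}$ generates a copy of $V$ \cite{Li}. Hence $M$ is a direct sum of copies of $V$, and so is every admissible module.
\end{proof}

Combining Lemma \ref{LJ}, Proposition \ref{Phol} and Theorem \ref{Known}, we obtain Theorem \ref{TJ}.

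\subsection{The upper bound for $\dim V_2$}
In this subsection $V$ is unitary. Put $\xi=G_{-5/2}\sigma\in U_4^+$ and $X=\|\xi\|^2$. By \eqref{Gsigma} and Lemma \ref{Lchar},
\begin{equation}\label{X}
X=99+\frac{\dim V_2-196884}{2048}.
\end{equation}

\begin{proposition}\label{Pbound}
We have $X\le99$. If $X=99$, then $V$ satisfies \eqref{Cond}.
\end{proposition}
\begin{proof}
Since $G_{5/2}\xi=X\sigma$, Proposition \ref{Panti} gives $X^2+\|G_{-5/2}\xi\|^2=104X$. Also
\[
(G_{-5/2}\xi,L_{-5}\sigma)=5(G_{5/2}\xi,\sigma)=5X,\qquad\|L_{-5}\sigma\|^2=495.
\]
Therefore
\[
0\le\|G_{-5/2}\xi-L_{-5}\sigma\|^2=(99-X)(X+5),
\]
and $X\le99$.

If $X=99$, then $G_{-5/2}^2\sigma=L_{-5}\sigma$. Let $m\in\{2,4,6\}$ and $r=(5-m)/2$. Applying $L_{r+5/2}$, we get $G_r\xi+G_{-5/2}G_r\sigma\in\vir$, so $G_r\xi\in\vir$ by \eqref{low}. By \eqref{Gsigma} and \eqref{ee}, $\xi\in2^{-8}\sqrt{32}\,e+\vir\otimes\vir$. Hence $G_re\in\vir\cap V_m$. Now \eqref{pair} and \eqref{ee} give $(\kappa_m,P_m)=0$.
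\end{proof}

A strongly rational holomorphic VOA of central charge $24$ has character $J+\dim V_1$ \cite{Zh}. Combining this with \eqref{X}, Propositions \ref{Phol} and \ref{Pbound} and Theorem \ref{Known}, we obtain Theorem \ref{TKiss}.

\section{Unitary VOAs of maximal growth}\label{sec:5}
In this section we prove Theorem \ref{MainT}. Thus $V$ is unitary and $V_1$ is arbitrary. We use only $U^+$ and $T^+$, so the indices of $G$ lie in $\Z+\frac12$.

\subsection{The upper bound for $Q(V)$}

\begin{lemma}\label{Lbd}
On $U^+_m$ we have $\|G_r\|^2\le16r^2+2(N+1)m$, and $\|t_n\|=O(m)$ for fixed $n$.
\end{lemma}
\begin{proof}
Let $\nu_a^\pm$ be the Virasoro vector of the Heisenberg subalgebra generated by $h^a\otimes\1\pm\1\otimes h^a$. Then $h^a\otimes h^a=\nu_a^--\nu_a^+$, and $0\le(\nu_a^\pm)_0\le L_0$ by unitarity. Hence $t_0\le(N+1)L_0$. The first bound now follows from
\[
\|G_ru\|^2+\|G_{-r}u\|^2=((2t_0+16r^2-4)u,u),
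\]
and the second from $2t_n=G_{n-1/2}G_{1/2}+G_{1/2}G_{n-1/2}$.
\end{proof}

\begin{notation}
Put $\Gamma(z)=\sum_rG_rz^{-r}$ and $c(z)=(1-z^2)^3/32$. For $v,v'\in T^+$ and $0<z<1$, put
\[
\beta_z(v,v')=c(z)\,(\Gamma(z)v,\Gamma(z)v').
\]
\end{notation}

By Lemma \ref{Lbd} and adjointness, this series converges. Since $c(z)\sum_{r>0}16r^2z^{2r}\to1$, it stays bounded as $z\to1$.

\begin{lemma}\label{Lsup}
The character $\chi_V$ converges on the upper half plane, and
\[
\limsup_{z\to1}\beta_z(\sigma,\sigma)=Q(V),\qquad\limsup_{z\to1}\beta_z(v,v)\le\|v\|^2\quad(v\in T^+).
\]
In particular $Q(V)\le1$.
\end{lemma}
\begin{proof}
By \eqref{Gsigma} and Lemma \ref{Lbd}, the left side in Lemma \ref{Lchar} converges for $|\lambda|<1$. So $q\chi_V$ continues analytically along $0<q<1$. Its coefficients are non-negative, so it converges for $|q|<1$ by Pringsheim's theorem. For $z^2=\lambda=\lambda(iy)$, Lemma \ref{Lchar} gives
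\[
\beta_z(\sigma,\sigma)=\lambda^{1/2}(1-\lambda)^2\chi_V(iy)/256.
\]
As $y\to+0$ we have $1-\lambda(iy)=\lambda(i/y)\sim16e^{-\pi/y}$, which proves the first formula.

Next write $v=\sum_hv_h$, where $v_h$ has weight $h$, and choose an integer $b$ larger than all these weights. Put $u_m=\sum_hG_{h-m}v_h\in U_m^+$. Since $\Gamma(z)\sum_hz^hv_h=\sum_mz^mu_m$, we have
\[
\beta_z(v,v)=c(z)\sum_mz^{2m}\|u_m\|^2+o(1).
\]
Fix an integer $l\ge1$. For an integer $p>0$ put $A=\sum_{p-b<r<p+l}G_{-r}$, a sum of $l+b$ terms. For $p\le m<p+l$, the component of $Av$ of weight $m$ is $u_m$. All weights in $Av\in U^+$ are $p+O(1)$, so Proposition \ref{Panti} and Lemma \ref{Lbd} give
\[
\|A^*Av\|^2\le((AA^*+A^*A)Av,Av)\le\bigl(16(l+b)p^2+O(p)\bigr)\|Av\|^2.
\]
Since $\|Av\|^2\le\|v\|\,\|A^*Av\|$, it follows that
\[
\sum_{m=p}^{p+l-1}\|u_m\|^2\le\|Av\|^2\le\bigl(16(l+b)p^2+O(p)\bigr)\|v\|^2.
\]
Multiplying by $c(z)z^{2p}$ and summing over $p$, we get $l\limsup\beta_z(v,v)\le(l+b)\|v\|^2$. Now let $l\to\infty$.
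\end{proof}

\subsection{Inequalities on the twisted module}

\begin{notation}
For finite sums $p=\sum_np_nx^n$ and $f=\sum_rf_rx^r$ with real coefficients, and for $a\in U^+$, put $a(p)=\sum_np_na_n$ and $G(f)=\sum_rf_rG_r$. The coefficients may be polynomials in $z$. Put
\[
w_z=(1-zx)(1-z/x).
\]
It vanishes at $x=z$ and is invariant under $x\mapsto1/x$.
\end{notation}

\begin{lemma}\label{Lcomm}
\begin{enumerate}[{\rm (1)}]
\item If $a\in U_k^+$ and $p$ is divisible by $w_z^k$, then $a(p)$ and $a(p)^*$ commute with $\Gamma(z)$ on $U^+$ and on $T^+$.
\item If $f$ is divisible by $w_z^3$, then $G(f)$ and $G(f)^*$ anticommute with $\Gamma(z)$ on $U^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{comm}, $[a(p),\Gamma(z)]$ on $U^+$ involves only the derivatives of $p$ at $x=z$ of order less than $k$. So $a(p)$ commutes with $\Gamma(z)$ and with $\Gamma(1/z)$ on $U^+$. By \eqref{adj}, the same is true of $a(p)^*$. Taking adjoints, and using $\Gamma(z)^*=\Gamma(1/z)$, gives the assertion on $T^+$.

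By Proposition \ref{Panti}, the anticommutator of $G(f)$ and $\Gamma(z)$ on $U^+$ is
\[
2f(z)\sum_nt_nz^{-n}+\bigl((16(x\partial_x)^2-4)f\bigr)(z).
\]
This gives (2).
\end{proof}

\begin{lemma}\label{Llim}
If $Q(V)=1$, then there is a sequence of values $z\to1$ along which $\beta_z(v,v')\to(v,v')$ for all $v,v'\in T^+$.
\end{lemma}
\begin{proof}
By a diagonal argument, we can choose the sequence so that $\beta_z$ converges pointwise to a form $\beta$ with $\beta(\sigma,\sigma)=1$. By Lemma \ref{Lsup}, the form $B=(\ ,\ )-\beta$ is positive semidefinite. So its radical contains $\sigma$.

Let $a\in U_k^+$, $g\in\R[x^{\pm1}]$ and $p=gw_z^k$. By Lemma \ref{Lcomm},
\[
\beta_z(a(p)v,v')=\beta_z(v,a(p)^*v')
\]
as formal series in $z$. Both sides converge, so the identity holds for $0<z<1$. Passing to the limit, we see that $a(gw_1^k)$ preserves the radical of $B$.

Since $w_1$ is invertible in $\R((x))$, for given $n$ and $v$ we can choose $g$ so that $gw_1^k-x^n$ contains only powers $x^j$ with $a_jv=0$. Then $a(gw_1^k)v=a_nv$. So the radical is a $U^+$-submodule containing $\sigma$, and hence it is $T^+$.
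\end{proof}

Now fix $g\in\R[x^{\pm1/2}]$ and put $f=gw_z^3$. Let $k$ run through the non-negative numbers such that $x^kg\in x^{1/2}\R[x^{\pm1}]$, and let $d_k\ge0$ be numbers of at most polynomial growth in $k$. Put $A_k(z)=G(x^kf)$.

\begin{proposition}\label{Ptransfer}
Assume that $Q(V)=1$. Let $Z(z)$ be a finite sum of operators $a(p)$, each with $a\in U_j^+$ and $p\in w_z^j\R[x^{\pm1},z]$ for some $j\ge0$. If $Z(z)=\sum_kd_kA_k(z)^*A_k(z)$ on $U^+$, then
\[
(Z(1)v,v)\ge\sum_kd_k\|A_k(1)v\|^2\qquad\text{for all }v\in T^+.
\]
\end{proposition}
\begin{proof}
We omit $z$ from the notation. For $0<z<1$, the components of $\Gamma v$, and of $\Gamma u$ for $u\in U^+$, decay exponentially. By Lemma \ref{Lbd}, the operators $A_k$, and $Z$ on $U^+$, are polynomially bounded in the weight. So all sums below converge absolutely. By Lemma \ref{Lcomm} (1),
\begin{equation}\label{sum}
\beta_z(Zv,v)=c(z)(Z\Gamma v,\Gamma v)=\sum_kd_k\,c(z)\|A_k\Gamma v\|^2.
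\end{equation}
Expanding $\|A_k\Gamma v+\Gamma u\|^2\ge0$ and using Lemma \ref{Lcomm} (2), we get
\[
c(z)\|A_k\Gamma v\|^2\ge2\beta_z(v,A_k^*u)-c(z)\|\Gamma u\|^2.
\]
For large $r,s$, Proposition \ref{Panti} gives
\[
(G_{-r}u,G_{-s}u)=2(t_{s-r}u,u)+(16r^2-4)\delta_{r,s}\|u\|^2,
\]
so $c(z)\|\Gamma u\|^2\to\|u\|^2$ as $z\to1$.

Take $u=A_k(1)v$, and let $z\to1$ along the sequence of Lemma \ref{Llim}. Then $\liminf c(z)\|A_k\Gamma v\|^2\ge\|A_k(1)v\|^2$. The assertion follows from \eqref{sum} and Fatou's lemma.
\end{proof}

\subsection{The case $V_1\ne0$}

\begin{lemma}\label{LSug}
If $Q(V)=1$, then $S=\frac N{12}\omega$.
\end{lemma}
\begin{proof}
Take $g=x^{1/2}+x^{-1/2}$, $d_0=1$ and $d_k=0$ for $k>0$. The operator $A=G(f)$ is symmetric. By Proposition \ref{Panti}, on $U^+$ its square equals $Z=t(f^2)+\text{(a scalar)}$. So Proposition \ref{Ptransfer} applies. From now on let $z=1$. Then the symmetric operator $Z-A^2$ is positive semidefinite on $T^+$.

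Put $t'=t-(1+\frac N{24})\nu$ and $\psi=t'_{-1}\sigma$. By Lemma \ref{Lt}, $t'_n\sigma=0$ for $n\ge0$, and $\psi=\frac14(S-\frac N{12}\omega)$. Also $L_1\psi=2t_0'\sigma=0$. By symmetry in the three indices,
\[
[\nu(f^2),A]=\sum_{r,r',s}f_rf_{r'}f_s\Bigl(\frac{r+r'}2-s\Bigr)G_{r+r'+s}=0.
\]
Let $v=A\1\in T^+$. Since $A^2\1=Z\1$, formula \eqref{comm} gives
\[
(Z-A^2)v=[Z,A]\1=[t'(f^2),A]\1=\sqrt{32}\sum_{n\ge0}(f^3)_{-5/2-n}\frac{L_{-1}^n\psi}{n!}.
\]
The vector $v$ is a combination of the $L_{-1}^n\sigma$, and these are orthogonal to all $L_{-1}^{n'}\psi$. Thus $((Z-A^2)v,v)=0$, and positivity forces $(Z-A^2)v=0$. The coefficient of $x^{-21/2}$ in $f^3$ is non-zero, so $L_{-1}^8\psi=0$. Hence $\psi=0$.
\end{proof}

\begin{proposition}\label{PCase1}
If $Q(V)=1$ and $V_1\ne0$, then $V$ is strongly rational and holomorphic.
\end{proposition}
\begin{proof}
By unitarity, $V_1$ is reductive. The operator $S_0$ acts by $2$ on its centre, and by $2$ plus a positive Casimir eigenvalue on each simple ideal. By Lemma \ref{LSug}, it acts on $V_1$ by $N/12$. So $V_1$ is either abelian of dimension $24$ or semisimple. In both cases $\omega$ is the Sugawara vector of $V_1$.

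Suppose that $V_1$ is abelian. Then the subspace of charge zero is $M(1)^{\otimes24}$. Since $V$ is simple and self-dual, the charges form an even lattice $K$, and each occurs with multiplicity one. Thus $\chi_V=\Theta_K/\eta^{24}$. It follows that $Q(V)$ is $(\det K)^{-1/2}$ if $K$ has rank $24$, and is $0$ otherwise. So $K$ is unimodular of rank $24$, and $V\cong V_K$ by \cite{LX}. This VOA is strongly rational and holomorphic.

Suppose that $V_1$ is semisimple. By unitarity, it generates a tensor product of simple affine VOAs at positive integral levels. As a simple conformal extension of this subVOA, $V$ is strongly rational \cite{ABD,HKL}. Let $W^0=V,W^1,\dots,W^d$ be its irreducible modules. They are sums of integrable modules, so their weights are non-negative and $\ell_{-1}$ kills their vectors of weight $0$. By \cite{Li}, $W^j$ therefore has positive weights for $j\ne0$.

Now $\chi_V(-1/\tau)=\sum_jS_{0j}\chi_{W^j}(\tau)$ by \cite{Zh}, which gives $S_{00}=Q(V)=1$. On the other hand, $S_{0j}>0$ for all $j$ and $\sum_jS_{0j}^2=1$ \cite{DJX,Hu08}. Hence $d=0$.
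\end{proof}

\subsection{The case $V_1=0$}
The sum of squares used in this subsection is modelled on the quantum energy inequalities of Fewster and Eveson \cite{FE}.

\begin{proposition}\label{PCase2}
If $Q(V)=1$ and $V_1=0$, then $X\ge99$.
\end{proposition}
\begin{proof}
Put $\gamma^j=G_{3/2-j}G_{-3/2}\1\in U_j^+$. Thus
\[
\gamma^0=32\cdot\1,\quad\gamma^1=0,\quad\gamma^2=2\nu,\quad\gamma^3=L_{-3}\1,\quad\gamma^4=32\varepsilon_4.
\]
By Proposition \ref{Panti}, $(y-x)^3G(y)G(x)$ is symmetric in $x,y$ on $U^+$. Its Taylor coefficients at $y=x$ are translation covariant fields on $U^+$. By \eqref{comm} and its adjoint, they are local with all vertex operators of $U^+$. So the uniqueness theorem \cite[Theorem 4.4]{Ka} gives the expansion
\[
G(y)G(x)=\sum_{j\ge0}Y(\gamma^j,x)(y-x)^{j-3}\qquad\text{on }U^+.
\]

Take $g=1$, so that $f=w_z^3$, and $d_k=k$ for $k=\frac12,\frac32,\dots$. Then on $U^+$,
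\[
\sum_kkA_k^*A_k=\Res_x\Res_y\,f(x)f(y)\frac{xy(x+y)}{2(y-x)^2}\,G(y)G(x),
\]
expanded in the domain $|y|>|x|$. The matrix coefficients of the integrand are antisymmetric rational functions. Expanding in $|y|<|x|$ instead therefore changes the sign of the result, so the right side is one half of $\Res_{x=0}\Res_{y=x}$ of the integrand. Hence
\begin{equation}\label{QEI}
\sum_kkA_k^*A_k=Z\quad\text{on }U^+,\qquad Z=\tfrac12\gamma^4(f^2)+\sum_{j=0}^3\gamma^j(fp_j),
\end{equation}
where the $p_j\in\R[x^{\pm1},z]$ do not depend on $V$. By Proposition \ref{Ptransfer}, at $z=1$ we have
\begin{equation}\label{ineq}
(Z\sigma,\sigma)-\sum_kk\|A_k\sigma\|^2\ge0.
\end{equation}

To evaluate the left side, we compare it with the Neveu--Schwarz vertex superalgebra of central charge $48$. There $D_{r,s}=0$ identically, and the derivation of \eqref{QEI} is valid on the whole space. So the left side of \eqref{ineq} vanishes there for the vector $\sigma=G_{-3/2}\1/\sqrt{32}$.

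The terms of $(Z\sigma,\sigma)$ with $j\le3$, and the norms $\|G_r\sigma\|^2$ with $r\ge-3/2$, are determined by the Virasoro algebra. They are thus the same in both settings. The only other numbers which occur are $(\gamma^4_0\sigma,\sigma)$ and $\|G_{-5/2}\sigma\|^2$. In $T^+$ both equal $X$. In the Neveu--Schwarz algebra both equal $99$; for the first, note that
\[
\gamma^4_0\sigma=\sum_{r\ge-1/2}(r+\tfrac32)G_{-r}G_r\sigma=(3+96)\sigma.
\]

Finally, $f=(2-x-x^{-1})^3$, so the constant term of $f^2$ is $\binom{12}6=924$. The mode $G_{-5/2}$ occurs only in $A_{1/2}$, with coefficient $-1$. Hence the left side of \eqref{ineq} is $\frac12(924-1)(X-99)$, and $X\ge99$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainT}]
The convergence of $\chi_V$ and the bound $Q(V)\le1$ are contained in Lemma \ref{Lsup}. The implication (3)$\Rightarrow$(2) is Zhu's theorem \cite{Zh}, and (2)$\Rightarrow$(1) holds because $\chi_V(i/y)\sim e^{2\pi/y}$. The implication (1)$\Rightarrow$(3) is Proposition \ref{PCase1} if $V_1\ne0$. If $V_1=0$, it follows from Propositions \ref{PCase2}, \ref{Pbound} and \ref{Phol}. The last assertion follows from Theorem \ref{Known} and the unitarity of the $71$ VOAs.
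\end{proof}

\appendix
\section{The differential equation used in Section \ref{sec:4}}
In this appendix we prove Lemma \ref{LODE}. Assume that $V_1=0$ and that \eqref{Cond} holds.

\subsection{Explicit description of the Casimir vectors}
We have $\kappa_0=196883\cdot\1$, $\kappa_1=0$ and
\[
\ell_n\kappa_m=(m+n-2)\kappa_{m-n}\qquad(n\ge1).
\]
For odd $m$, skew symmetry gives $\kappa_m\in\ell_{-1}V$, so $(\kappa_m,P_m)=0$. Together with \eqref{Cond}, this shows that $\kappa_m\in\vir$ for $m\le6$. Since $\vir$ has no primary vector of positive weight, the recursion determines these vectors (cf.\ \cite{Ma,Mi23}):
\begin{gather}
\kappa_2=\tfrac{196883}6\ell_{-2}\1,\qquad\kappa_3=\tfrac{196883}{12}\ell_{-3}\1,\notag\\
\kappa_4=\bigl(8319\ell_{-4}+\tfrac{30503}{12}\ell_{-2}^2\bigr)\1,\qquad\kappa_5=\bigl(5546\ell_{-5}+\tfrac{30503}{12}\ell_{-3}\ell_{-2}\bigr)\1,\notag\\
\kappa_6=\bigl(3492\ell_{-6}+\tfrac{15623}{12}\ell_{-4}\ell_{-2}+\tfrac{1271}2\ell_{-3}^2+124\ell_{-2}^3\bigr)\1.\label{kappa6}
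\end{gather}

\subsection{Proof of Lemma \ref{LODE}}
Identify $V$ with Zhu's isomorphic VOA on the cylinder, and let $Z_M(v)$ be the formal trace function of $v$ on $M$. Let $E_4,E_6$ be the normalized Eisenstein series and $\vartheta$ the Serre derivative. The recursion formulas of \cite[Section 4.3]{Zh} are identities of formal $q$-series, and they need neither rationality nor $C_2$-cofiniteness.

Applied to $\kappa_6=\sum_iu^i_{(-3)}u^i$, they express $Z_M(\kappa_6)$ as a universal linear combination of $E_4Z_M(\kappa_2)$ and $E_6Z_M(\kappa_0)$. For $v\in\vir$ of weight $2k$, they express $Z_M(v)$ as a modular differential operator of weight $2k$ applied to $\chi_M$. In this operator the coefficient of $\vartheta^k$ is the coefficient of $\ell_{-2}^k\1$ in $v$. By \eqref{kappa6}, we obtain
\[
(\vartheta^3+aE_4\vartheta+bE_6)\chi_M=0,
\]
with constants $a,b$ independent of $V$ and $M$.

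By Lemma \ref{LJ}, $V^\natural$ satisfies \eqref{Cond}, so $J$ is a solution. From $E_4\vartheta J=-E_6j$ and $\vartheta^3J=E_6(384-\frac{14}9j)$, we find $a=-\frac{290}{279}$ and $b=\frac{16}{31}$. The indicial polynomial is
\[
\alpha(\alpha-\tfrac16)(\alpha-\tfrac13)+a\alpha+b=(\alpha+1)\bigl(\alpha^2-\tfrac32\alpha+\tfrac{16}{31}\bigr).
\]
The quadratic factor has discriminant $23/124$, so $-1$ is the only rational root. Hence a solution in $q^\alpha\C[[q]]$ with $\alpha$ rational is determined by its coefficient of $q^{-1}$, and is a multiple of $J$. \qed

\end{document}
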